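\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\ceil}{\mathrm{ceil}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\tO}{\tilde{O}}

\title{Strongly Polynomial Maximum Flow in Near-Quadratic Time\\ via Lazy Push-Relabel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
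We show that a maximum flow in an $n$-vertex directed graph with arbitrary real capacities can be found deterministically in $O(n^2\log^5 n)$ time, using only additions, subtractions and comparisons of capacities. This improves the randomized $O(n^2\log^{19}n\log U)$ bound of [Bernstein--Blikstad--Li--Saranurak--Tu 2025] for integer capacities up to $U$, and removes the dependence on $U$ altogether. To our knowledge it is the first strongly polynomial algorithm that runs in near-linear time on dense graphs, where the $O(mn)$ bound of Orlin and of King, Rao and Tarjan is cubic.

The algorithm is a variant of push-relabel. It uses no expanders and no continuous optimization, and its only nontrivial subroutine is the link-cut tree.
\end{abstract}

\section{Introduction}

The running time of a maximum flow algorithm is usually measured in one of two ways. A \emph{weakly polynomial} bound assumes integer capacities of size at most $U$ and may depend on $\log U$. A \emph{strongly polynomial} bound counts arithmetic operations and depends only on the number $n$ of vertices and the number $m$ of arcs. Bounds of the first kind have improved greatly in recent years, while those of the second kind have hardly moved. We review both below.\footnote{The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$, and in weakly polynomial bounds also in $U$. \emph{Near-linear} means $\tO(m)$.}

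\paragraph{Weakly Polynomial Algorithms.}
Goldberg and Rao \cite{GR98} obtained the bound $\tO(m\min\{m^{1/2},n^{2/3}\})$. Interior point methods combined with dynamic data structures later gave $\tO(m+n^{1.5})$ time \cite{vdB21} and $m^{1+o(1)}\log U$ time \cite{CKL22}. Very recently, Wice \cite{Wic26} gave a randomized $\tO(m)$ time algorithm based on convex optimization over the cuts of a congestion approximator.

\paragraph{Combinatorial Algorithms.}
Bernstein, Blikstad, Saranurak and Tu \cite{BBST24} introduced \emph{weighted push-relabel} and used it, with weights taken from a directed expander hierarchy, to reach $n^{2+o(1)}\log U$ time. Bernstein, Blikstad, Li, Saranurak and Tu \cite{BBLST25} simplified the hierarchy by adding shortcuts and obtained a randomized $O(n^2\log^{19}n\log U)$ time algorithm. For vertex capacities they also gave a deterministic one, with running time $O(n^2\log^{46}n\log U)$. Since then, Haeupler, Jiang and Saranurak \cite{HJS26} have found a combinatorial minimum-cost flow algorithm that is almost linear on dense graphs. Li and Wice \cite{LW26}, building on \cite{Li26}, have computed maximum flows in almost-linear time without an interior point method. None of these algorithms is strongly polynomial.

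\paragraph{Strongly Polynomial Algorithms.}
The first such algorithms are due to Dinic \cite{Din70} and to Edmonds and Karp \cite{EK72}, and Karzanov \cite{Kar74} reached $O(n^3)$ in 1974. Dynamic trees \cite{ST83} and push-relabel \cite{GT88} led to $\tO(mn)$. The algorithms of King, Rao and Tarjan \cite{KRT94} and Orlin \cite{Orl13} together give $O(mn)$, and Cheriyan, Hagerup and Mehlhorn \cite{CHM96} obtained $O(n^3/\log n)$. We know of no published bound for general graphs that beats $mn$ by more than a logarithmic factor. For structured instances, Dadush, Orlin, Sidford and V\'egh \cite{DOSV25} do better. In particular they solve bipartite $b$-matching in $n^{\omega+o(1)}$ time, where $\omega$ is the matrix multiplication exponent.

\paragraph{Our Result.}
We remove both the factor $\log U$ and the randomization from the main theorem of \cite{BBLST25}, and lower the exponent of the logarithm from $19$ to $5$.

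\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex directed graph with nonnegative real capacities, and let $s\ne t$ be vertices. A maximum $(s,t)$-flow can be computed deterministically in $O(n^2\log^5 n)$ time. The only operations on real numbers are addition, subtraction and comparison. If the capacities are integers of size at most $U$, then the flow is integral and every number computed is an integer of $O(\log(nU))$ bits.
\end{theorem}

Here $G$ has no parallel arcs; otherwise we first combine them in $O(m)$ time. Since a dense graph takes $\Omega(n^2)$ time to read, the bound is optimal as a function of $n$ up to the factor $\log^5n$. It improves on $O(mn)$ as soon as the average degree is $\omega(\log^5n)$. It is not near-linear on sparse graphs, and we do not know whether a strongly polynomial $\tO(m)$ bound is possible.

\paragraph{Vertex Capacities.}
The usual reductions, which at most double the number of vertices and add a source and a sink, give the following. It improves the vertex-capacitated bound of \cite{BBLST25} and the $b$-matching bound of \cite{DOSV25}.

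\begin{corollary}
Vertex-capacitated maximum flow and maximum bipartite $b$-matching on $n$ vertices can be solved deterministically in strongly polynomial time $O(n^2\log^5n)$.
\end{corollary}

\paragraph{Techniques.}
From weighted push-relabel \cite{BBST24,BBLST25} we take the idea that an arc needs little attention if the label of its tail may exceed the label of its head by a large amount. Those papers compute the allowed amounts in advance from an expander hierarchy. We replace the hierarchy by a local rule. Roughly, a vertex may stand $g$ levels above a residual out-neighbor if it has $g$ residual in-arcs of comparable capacity, all from vertices at most $g$ levels below it. Storing outdated copies of labels, and counting in-neighbors with nearby labels, are ideas from the incremental cycle detection algorithm of Bender, Fineman, Gilbert and Tarjan \cite{BFGT16}. There arcs never disappear. Our main task is to maintain the rule while flow saturates the arcs on which it relies.

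The rule is applied separately to each class of edges of comparable capacity, and the running time grows with the number of classes that exist at once. We keep this number at $O(\log n)$. Following \cite{CHM96}, we reveal edges in decreasing order of capacity and let each vertex hold back enough excess to saturate its hidden edges. Classes whose capacities far exceed the remaining flow are then truncated to a common size and merged, on the binary-counter schedule of Bentley and Saxe \cite{BS80}. Capping capacities at the remaining flow value is standard, but we must do it in a way that preserves the local rule.

\section{Preliminaries}

\subsection{Basic Definitions}

\paragraph{Model.}
An operation on $O(\log n)$-bit integers takes unit time, as does an addition, subtraction or comparison of reals. Multiplying a real by an integer of size $n^{O(1)}$ takes $O(\log n)$ additions. Logarithms are to base $2$.

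\paragraph{Edges and Preflows.}
Let $c(u,v)\ge0$ be the capacity from $u$ to $v$, which is zero if there is no such arc. An \emph{edge} is an unordered pair $\{u,v\}$ of distinct vertices with $c(u,v)+c(v,u)>0$, and its two \emph{arcs} are $(u,v)$ and $(v,u)$. From now on $m\le n^2$ is the number of edges. For an antisymmetric function $f$ on the arcs, let $\ex_f(v)=\sum_u f(u,v)$. We call $f$ a \emph{preflow} if $f\le c$ and $\ex_f(v)\ge0$ for all $v\ne s$. Let $\nu$ be the maximum flow value. Every preflow has $\ex_f(t)\le\nu$.

\paragraph{Residual Capacities.}
The algorithm maintains $f$ and \emph{residual capacities} $r$ with $0\le r\le c-f$, starting from $f=0$ and $r=c$. \emph{Pushing} $\delta\le r(u,v)$ along $(u,v)$ adds $\delta$ to $f(u,v)$ and $r(v,u)$, and subtracts it from $f(v,u)$ and $r(u,v)$. In Section~\ref{sec:classes} we also lower $r$ without changing $f$. The \emph{width} of an edge $\{u,v\}$ is $r(u,v)+r(v,u)$. Pushes do not change it.

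\subsection{Link-Cut Trees}

\begin{theorem}[\cite{ST83}]\label{thm:st}
A rooted forest on $N$ nodes, with a real capacity on each pointer from a child to its parent, can be maintained deterministically under the following operations in $O(\log N)$ amortized time each: add a pointer from a root to a node of another tree; delete a pointer; read a capacity; find the root of a node; find a pointer of minimum capacity on the path from a node to its root; subtract a number from all capacities on that path. Moreover, the cycles of a flow on $m$ edges can be cancelled in $O(m\log n)$ time. Capacities are only added, subtracted and compared.
\end{theorem}

Consequently a preflow can be turned into a flow with the same excess at $t$ in $O(m\log n)$ time. One cancels its cycles and returns the other excesses to $s$ in reverse topological order \cite{GT88}.

\subsection{Key Concepts: Classes, Records, and Ceilings}

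\paragraph{Labels and Classes.}
Let $H=33n$. Each vertex has a \emph{label} $y(v)\in\{0,\dots,H\}$. We fix $y(s)=H$ and $y(t)=0$. All other labels start at $0$ and only increase.

Each edge is either \emph{hidden} or belongs to exactly one \emph{class}. A class $K$ is a set of edges with a \emph{unit} $\mu_K>0$, and neither changes while the class exists. The \emph{reserve} $\res(v)$ is the sum of $r(v,u)$ over the hidden edges $\{v,u\}$. The \emph{surplus} of $v$ is $x(v)=\ex_f(v)-\res(v)$. A vertex $v\notin\{s,t\}$ is \emph{active} if $x(v)>0$ and $y(v)<H$.

\paragraph{Records and Current Arcs.}
For each edge $\{v,u\}$ in a class, $v$ keeps a \emph{record} $\rec_v(u)\le y(u)$. It is the label that $u$ had when the edge was last looked at. In each class, $v$ has at most one \emph{current arc} $(v,u)$, and this arc has $r(v,u)>0$. The two arcs of an edge are never current together. The edge $\{v,u\}$ is \emph{open at $v$} if $r(v,u)>0$ or $(u,v)$ is current.

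\begin{definition}[Ceiling]
For a vertex $v$ and a class $K$, let $\low(v,K)$ be the smallest record $\rec_v(u)$ among the edges of $K$ that are open at $v$, or $H$ if there are none. For an integer $\theta$ let
\[
\inc(v,K,\theta)=\frac1{\mu_K}\sum_{\substack{\{u,v\}\in K\\ \rec_v(u)\ge\theta}} r(u,v),
\qquad\text{and let}\qquad
\ceil(v,K)=\max_{\theta\le\low(v,K)}\bigl(\theta+\inc(v,K,\theta)\bigr).
\]
We say that $K$ \emph{blocks} $v$ if $y(v)>\ceil(v,K)$.
\end{definition}

\begin{observation}\label{obs:ceil}
The ceiling does not decrease when a record increases or when $\low(v,K)$ increases. Since $\ceil(v,K)\ge\low(v,K)$, a class that blocks $v$ has an edge open at $v$ whose record is less than $y(v)$.
\end{observation}

\begin{definition}[Valid State]
The state of the algorithm is \emph{valid} if the following hold.
\begin{enumerate}[(V1)]
\item Every edge of every class $K$ has width in $[\mu_K/2,\,2\mu_K]$.
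\item $y(v)\le\ceil(v,K)+2$ for every vertex $v$ and class $K$.
\item Every $v\ne s$ with $y(v)>0$ has $x(v)\ge0$, and no flow has been pushed out of a vertex whose label is $0$.
\end{enumerate}
\end{definition}

By (V3), $f$ is a preflow in every valid state.

\section{Technical Overview}

Classical push-relabel requires $y(v)\le y(u)+1$ for every residual arc $(v,u)$. A single unused label then separates $s$ from $t$. The price is that an edge whose endpoints climb together is inspected at every level, which costs $\Theta(mn)$ in the worst case.

\paragraph{Why the Weaker Condition Suffices.}
Under (V2) a residual arc may drop by $g$ levels, but only if its tail has $\Omega(g)$ in-neighbors that are not far below it. There are $33n$ labels and only $n$ vertices, so some level has few vertices around it at every distance scale. We show that no residual arc of any class can drop across such a level.

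\paragraph{Maintaining the Condition.}
Flow that enters $v$ in class $K$ uses up residual in-capacity and lowers the ceiling. Flow that leaves $v$ in class $K$ raises the ceiling at exactly the same rate. So when $K$ blocks $v$, whatever enters in class $K$ is passed on at once in class $K$. This is why capacities within a class must be comparable.

\paragraph{Why Few Edges Are Inspected.}
A vertex inspects an edge only when it is blocked, that is, when it has little in-capacity from nearby labels. It then uses the edge for pushing, \emph{even uphill}, unless this would break (V2) at the other endpoint. In that case the other endpoint has little in-capacity from nearby labels. Either way the edge becomes a current arc, or an in-arc of a vertex that has few such in-arcs. Hence the edges recently inspected within a window of $g$ levels form a graph of average degree $O(g)$. Inspecting them once every $g$ levels costs $O(1)$ per vertex and level, and the full count loses only logarithmic factors.

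\paragraph{Removing the Dependence on Capacities.}
When no vertex is active, the flow still missing is at most the total width $F$ of the hidden edges. Residual capacities far above $F$ can then be lowered without affecting the optimum. We lower them almost proportionally, so that the ceilings do not drop, and this lets us merge classes of very different capacities.

\section{Lazy Push-Relabel}\label{sec:lazy}

This section presents the procedure \textsc{Discharge}. Between its calls, the outer algorithm creates classes, either by revealing hidden edges or by merging two classes, which then cease to exist. We use only the following facts about these operations. They change no label and leave all other classes untouched. A new class has no current arcs. A surplus changes only when an incident edge is revealed.

\begin{lemma}[Lazy Push-Relabel]\label{lem:lazy}
Started in a valid state, \textsc{Discharge} ends in a valid state with no active vertex, and it changes $f$ and $r$ only by pushes. Suppose that every call starts in a valid state with at most $L$ classes, and that the sizes of all classes ever created sum to $M$. Then all calls together take $O(M\log^2n+Ln^2\log^4n)$ time.
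\end{lemma}

The second result of this section extracts a cut from a valid state. We prove it first.

\begin{lemma}[Level Cut]\label{lem:cut}
In a valid state there is a level $\lambda\in\{0,\dots,H-1\}$ such that $r(v,u)=0$ for every edge $\{v,u\}$ that is not hidden and has $y(v)>\lambda\ge y(u)$.
\end{lemma}

\begin{proof}
We first find $\lambda$ such that
\begin{equation}\label{eq:sparse}
\text{for every integer $d\ge1$, fewer than $d/8$ vertices have labels in $(\lambda-d,\lambda+d]$.}
\end{equation}
If there is none, then $\{0,\dots,H-1\}$ is covered by integer intervals, each of size at most $16$ times the number of vertices with labels in it. A minimal subcover contains each integer at most twice. Hence $H\le32n$, a contradiction.

Fix a class $K$. For each $v$ let $\theta_v$ attain the maximum in $\ceil(v,K)$, and put $g_v=y(v)-\theta_v$. If $\{v,u\}\in K$ and $r(v,u)>0$, then $\theta_v\le\rec_v(u)\le y(u)$, so
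\begin{equation}\label{eq:drop}
g_v\ge y(v)-y(u).
\end{equation}
Call $v$ \emph{deep} if $y(v)>\lambda$ and $g_v\ge(y(v)-\lambda)/2$. By \eqref{eq:drop}, the upper endpoint of an edge of $K$ that violates the lemma is deep. So it suffices to show that no vertex is deep.

Otherwise let $v$ be a deep vertex of maximum label. Put $g=g_v$ and $D=y(v)-\lambda$, so that $1\le D\le2g$. By (V2) we have $\inc(v,K,\theta_v)\ge g-2$, and by (V1) each edge contributes at most $2$. So at least $g/2-1$ vertices $u$ have $\{u,v\}\in K$, $r(u,v)>0$ and $y(u)\ge y(v)-g$. Each of them has $y(u)<y(v)+D$. Indeed, otherwise \eqref{eq:drop} gives $g_u\ge y(u)-y(v)\ge(y(u)-\lambda)/2$, and $u$ is a deep vertex above $v$. Together with $v$, we have found at least $g/2$ vertices with labels in $(\lambda-4g,\lambda+4g]$. This contradicts \eqref{eq:sparse} for $d=4g$.
\end{proof}

The rest of the section proves Lemma~\ref{lem:lazy}.

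\subsection{The Algorithm}

Flow is routed through a forest. Its nodes are the vertices, the current arcs, and a \emph{port} $(v,K)$ for each class $K$ with an edge at $v$. Each node has at most one outgoing pointer. Pointers have capacities and are of three kinds.
\begin{itemize}
\item A current arc $(v,u)$ of class $K$ always has an \emph{arc pointer} to the port $(u,K)$, of capacity $r(v,u)$.
\item A \emph{drain} goes from a port $(v,K)$ to $v$. It is created with capacity $\mu_K$.
\item A \emph{feeder} goes from $v$ or from $(v,K)$ to the current arc of $v$ in $K$. It is created with capacity $3\mu_K$.
\end{itemize}
To push $\delta$ along a path or cycle of pointers, we subtract $\delta$ from their capacities, and thereby push $\delta$ along each current arc on it. A path between two vertices moves $\delta$ units of excess from the first to the second, and a cycle moves none. After a push, drains of capacity zero are deleted and saturated arcs stop being current.

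Whenever an arc stops being current, its node is deleted together with its arc pointer and its feeders. An arc carries at most $2\mu_K$ while it is current, so feeders never run out. The forest persists between calls. The nodes of a class are deleted when the class ceases to exist, and new ports have no pointers.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{Scan}$(v,K)$, called when $K$ blocks $v$ and $v$ has no current arc in $K$}
Among the edges of $K$ open at $v$, choose $\{v,u\}$ with the smallest record $\rec_v(u)$.\;
Set $\rec_v(u)\gets y(u)$ and $\rec_u(v)\gets y(v)$. If $(u,v)$ is current, it stops being current.\;
\If{$r(v,u)>0$}{
\eIf{\textup{(V2) would hold for $u$ and $K$ with $(v,u)$ current}}{
Make $(v,u)$ current, and delete the drain of $(u,K)$ if it has one.\;
}{
Do nothing. We say that $u$ \emph{refuses} the scan.\;
}}
\end{algorithm}

\begin{algorithm}[ht]
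\DontPrintSemicolon
\caption{\textsc{Discharge}}
\While{\textup{there is an active vertex $v$}}{
Let $\rho$ be the root of the tree containing $v$.\;
\uIf{\textup{$\rho$ is a vertex other than $v$}}{
\emph{Send:} along the path from $v$ to $\rho$, push the minimum of $x(v)$ and its capacities.\;
}
\uElseIf{\textup{$\rho=v$ and every port of $v$ has a drain}}{
\emph{Relabel:} increase $y(v)$ by $1$ and delete these drains.\;
}
\Else{
If $\rho$ is a port, let $(u,K)=\rho$. If $\rho=v$, let $(u,K)$ be a port of $v$ without a drain.\;
\lIf{\textup{$u$ has a current arc in $K$}}{add a feeder from $\rho$ to this arc.}
\lElseIf{\textup{$K$ blocks $u$}}{\textsc{Scan}$(u,K)$.}
\lElse{add a drain from $(u,K)$ to $u$.}
If a new pointer closes a cycle, push the minimum capacity of the cycle around it.\;
}}
\end{algorithm}

A current arc is never a root, so the cases of \textsc{Discharge} are exhaustive. A push around a cycle deletes one of its pointers, which restores a forest. A scan cannot close a cycle, because a new current arc has no feeders.

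\begin{lemma}\label{lem:valid}
Every step of \textsc{Discharge} keeps the state valid.
\end{lemma}

\begin{proof}
Widths do not change, so (V1) persists. Only active vertices are relabeled, and a send takes at most $x(v)$ from $v$. A vertex of label $0$ is never blocked, so it never gets a current arc. This gives (V3). We prove (V2) together with the following statement:
\begin{equation}\label{eq:drain}
\text{if $(v,K)$ has a drain of capacity $d$, then } y(v)+d/\mu_K\le\ceil(v,K)+1 .
\end{equation}
A drain is created only when $y(v)\le\ceil(v,K)$, so \eqref{eq:drain} holds at that time. Before a relabel of $v$, \eqref{eq:drain} gives $y(v)\le\ceil(v,K)+1$ for every port of $v$, and the other classes have ceiling $H$. Thus (V2) holds afterwards, and $v$ has no drains left.

In a scan, updating records and cancelling a current arc lower no ceiling, by Observation~\ref{obs:ceil}. Making $(v,u)$ current can lower only $\ceil(u,K)$. For this pair, (V2) is tested and the drain is deleted.

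Finally, consider a push. It changes flow only on current arcs. Their edges are open at both endpoints, so those at $v$ are counted in $\inc(v,K,\theta)$ for every $\theta\le\low(v,K)$. All these quantities therefore decrease by $z/\mu_K$, where $z$ is the net flow pushed into $v$ on edges of $K$. No edge becomes open, so $\low(v,K)$ does not decrease, and the ceiling drops by at most $z/\mu_K$. All flow entering $v$ in class $K$ passes through the port $(v,K)$. It leaves the port either through the drain or along the current arc of $v$ in $K$. Hence $z$ is at most the flow through the drain, and $z\le0$ if there is no drain. Both (V2) and \eqref{eq:drain} are preserved.
\end{proof}

\subsection{Counting Scans}

\begin{lemma}\label{lem:scans}
Under the assumptions of Lemma~\ref{lem:lazy}, there are $O(M\log n+Ln^2\log^3n)$ scans.
\end{lemma}

In the next three lemmas we fix a class $K$, and consider only its edges and the time during which it exists. We begin with the state in which a scan leaves an edge.

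\begin{lemma}\label{lem:outcome}
Suppose that $v$ scans $\{v,u\}$.
\begin{enumerate}[(a)]
\item If the scan is not refused, then until the next scan of this edge, $(u,v)$ is not current, and either $(v,u)$ is current or $r(v,u)=0$.
\item If the scan is refused, then $r(u,v)=0$ until the next scan of this edge. At the time of the refusal, $\theta+\inc(u,K,\theta)<y(u)$ for all $\theta\le y(v)$. In particular $y(v)<y(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only a scan makes an arc current, and only current arcs carry flow. An arc stops being current only when it is saturated or its edge is scanned. This proves (a). In case (b), (V2) holds for $u$ before the test but would fail with the edge open at $u$. So the edge is not open at $u$, and opening it would lower $\low(u,K)$ to $\rec_u(v)=y(v)$. The first fact gives $r(u,v)=0$, which persists because neither arc is current. The second gives the inequality.
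\end{proof}

Number the scans of an edge $1,2,\dots$, and let $\lo_i\le\hi_i$ be the labels of its endpoints at scan $i$. Both sequences are nondecreasing. Repeated scans force both endpoints to climb.

\begin{lemma}\label{lem:climb}
Whenever scans $i$ and $i+2$ exist, $\lo_{i+2}\ge\hi_i$ and $\hi_{i+2}>\hi_i$.
\end{lemma}

\begin{proof}
Write $y_i$ for the labels at scan $i$. Let $v$ perform scan $i+1$, and let $u$ be the other endpoint. By Observation~\ref{obs:ceil}, a scanning vertex is strictly above its record. Thus $y_{i+1}(v)>y_i(u)$, and so $y_{i+1}(v)\ge\hi_i$. It remains to show that $y_{i+2}(u)>y_{i+1}(v)$. If $u$ performs scan $i+2$, this follows from the same observation. If $v$ performs it, then scan $i+1$ was refused: otherwise, by Lemma~\ref{lem:outcome}(a), the edge would be current for $v$ or not open at $v$. Now Lemma~\ref{lem:outcome}(b) gives $y_{i+1}(u)>y_{i+1}(v)$.
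\end{proof}

Let $\alpha\le\beta$ be integers. An edge is \emph{confined to $[\alpha,\beta]$} at a given moment if its most recent scan has a number $i\ge2$ with $\alpha\le\lo_{i-1}$ and $\hi_i\le\beta$. The edges confined to a short window form a sparse graph.

\begin{lemma}\label{lem:confined}
At any moment, every vertex set $X$ spans at most $(2(\beta-\alpha)+2)\,|X|$ edges of $K$ that are confined to $[\alpha,\beta]$.
\end{lemma}

\begin{proof}
Assign each confined edge to one endpoint according to its most recent scan: to the refusing vertex if the scan was refused, and to the scanning vertex otherwise. Suppose that $k\ge1$ edges are assigned to $z$. Let $e$ be the one scanned last, and consider the time of that scan. We claim that then
\[
\alpha+\inc(z,K,\alpha)<y(z)\le\beta .
\]
If $z$ refused the scan, this is Lemma~\ref{lem:outcome}(b). If $z$ performed it, then just before the scan $\low(z,K)$ was the record of $z$ for $e$. That record was set by the previous scan of $e$, so it is at least $\alpha$. The claim follows because $K$ blocked $z$.

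Each of the other $k-1$ edges $\{z,u\}$ had already had its most recent scan at that time, so $\rec_z(u)\ge\alpha$. At most one of them was current for $z$. By Lemma~\ref{lem:outcome} the rest had $r(z,u)=0$, and hence $r(u,z)\ge\mu_K/2$. Therefore $(k-2)/2\le\inc(z,K,\alpha)<\beta-\alpha$. Summing over $z\in X$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scans}]
Fix a class $K$ and an edge $e\in K$ that is scanned $p$ times in $K$. Let $B=\lfloor p/3\rfloor$. Put $h_b=\hi_{3b}$ for $1\le b\le B$, and $g_b=h_{b+1}-h_b$ for $1\le b<B$. By Lemma~\ref{lem:climb}, $1\le g_b\le H$. Call an index $b\in\{2,\dots,B-2\}$ \emph{good} if $g_{b-1}\le2g_b$ and $g_{b+1}\le2g_b$.

From an index in this range that is not good, we can step to an adjacent index whose gap is more than twice as large. So every index is within distance $\log H$ of a good index, of $1$, or of $B-1$. If $q$ indices are good, it follows that $p=O((q+1)\log n)$. It thus suffices to show that there are $O(Ln^2\log^2n)$ good indices over all classes and edges.

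Let $b$ be good. Choose $j$ with $2^j\le g_b<2^{j+1}$, and a multiple $\ell$ of $2^j$ with $h_b<\ell\le h_{b+1}$. Charge $e$ to the triple $(K,j,\ell)$. Different good indices of $e$ give different values of $\ell$. Both endpoints of $e$ are below $\ell$ at scan $3b$. Both have reached $\ell$ by scan $3b+5$, since $\lo_{3b+5}\ge h_{b+1}$. Between these two scans, the most recent scan $i$ satisfies $\lo_{i-1}\ge\lo_{3b-1}\ge h_{b-1}$ and $\hi_i\le h_{b+2}$. As $b$ is good, $e$ is then confined to
\[
[\ell-6\cdot2^j,\ \ell+6\cdot2^j].
\]
In particular, it is confined to this window from the moment its first endpoint reaches $\ell$ until the moment its second endpoint does.

Now fix $(K,j,\ell)$. Let $X_{K,\ell}$ be the list of vertices that are relabeled to $\ell$ while $K$ exists, in order of time. Split the list into two halves. Every charged edge that joins the halves is confined to the window at one common moment, namely when the last vertex of the first half reaches $\ell$. By Lemma~\ref{lem:confined} there are $O(2^j|X_{K,\ell}|)$ such edges. Recursing on the two halves shows that $O(2^j|X_{K,\ell}|\log n)$ edges are charged to $(K,j,\ell)$.

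A vertex reaches $\ell$ at most once, and at most $L$ classes exist at that moment. Hence $\sum_K|X_{K,\ell}|\le Ln$. There are $O(\log n)$ values of $j$, each with at most $H/2^j$ values of $\ell$. The number of good indices is therefore $O(LnH\log^2n)$.
\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Lemma~\ref{lem:lazy}]
Validity is Lemma~\ref{lem:valid}. Let $S$ be the number of scans. Lemma~\ref{lem:scans} and the counts below hold for every finite prefix of the execution, so they also prove termination.

\emph{Number of steps.} There are at most $nH$ relabels. Arcs become current at most $S$ times, and each time they receive at most two feeders. A drain of class $K$ that runs out has carried $\mu_K$ units of flow. All of it arrived along current arcs of $K$, each of which carries at most $2\mu_K$. So at most $2S$ drains run out. At most $S$ drains are deleted by scans, at most $LnH$ by relabels, and at most $2M$ last as long as their class. In all, $O(S+LnH+M)$ pointers are created. This also bounds the number of pushes that delete a pointer.

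Every other push is a send that makes a non-root vertex inactive and delivers its surplus to a root. It reduces the number of active non-root vertices by one. That number grows only by one when a feeder is added, and by at most two when an edge is revealed. Hence there are $O(S+LnH+M)$ steps altogether.

\emph{Cost of a step.} We store the forest using Theorem~\ref{thm:st}. A pointer that closes a cycle is inserted only after the push around the cycle, if it survives. The values of $f$ and $r$ on a current arc are read from its arc pointer when needed. We keep explicitly the surpluses, the list of active vertices, and for each vertex the list of its ports without a drain. Each port keeps its open edges in a search tree ordered by record, which changes only at scans and saturations.

It remains to evaluate ceilings. For a port $(v,K)$, let $R$ be the sum of $r(u,v)$ over its edges. Let $W_i$ be the total width of its edges with $\rec_v(u)=i$. An edge with record below $\low(v,K)$ is not open at $v$, so $r(u,v)$ equals its width. Thus, for $0\le\theta\le\low(v,K)$,
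\[
\mu_K\bigl(\theta+\inc(v,K,\theta)\bigr)=R+\sum_{0\le i<\theta}(\mu_K-W_i),
\]
and negative $\theta$ never attain the maximum. The value $R$ changes only by the flow through the drain of the port and through a feeder from $v$ in class $K$. We update it when such a pointer is deleted, and read the at most two existing ones when $R$ is needed.

The maximum prefix sum is found with a segment tree over the labels. Only ranges that contain a record are stored. An empty range of length $2^k$ has sum and maximum prefix sum $2^k\mu_K$, which we tabulate for each class. A record update or a query takes $O(\log n)$ time. The test in \textsc{Scan} is the same query at $u$, with $\min\{\low(u,K),y(v)\}$ in place of $\low(u,K)$.

Building and discarding these structures costs $O(M\log n)$. The total time is $O((S+LnH+M)\log n)$, and Lemma~\ref{lem:scans} gives the stated bound.
\end{proof}

\section{Capacity Classes: Revealing and Merging}\label{sec:classes}

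This section gives the two operations that create classes. Let $F=\sum_v\res(v)$ be the total width of the hidden edges, and let $\Lambda=4n$. Since merging lowers residual capacities, we must make sure that an optimal solution stays within reach. A \emph{witness} is a preflow $f^*$ with $\ex_{f^*}(t)=\nu$ and $f^*-f\le r$ on all arcs, hidden or not. Initially every maximum flow is a witness. A push leaves $f+r$ unchanged, so it preserves witnesses.

\begin{lemma}\label{lem:witness}
Suppose that the state is valid, no vertex is active, and a witness exists. Then $\nu-\ex_f(t)\le F$, and some witness $f'$ satisfies $f'-f\le\min\{r,F\}$ on all arcs.
\end{lemma}

\begin{proof}
Let $f^*$ be a witness. Take $\lambda$ from Lemma~\ref{lem:cut} and put $T=\{v:y(v)\le\lambda\}$, so that $t\in T$ and $s\notin T$. Each $v\in T\setminus\{t\}$ is inactive and has $y(v)<H$, so $\ex_f(v)\le\res(v)$. Only hidden edges have residual capacity into $T$. Therefore
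\[
\nu\le\sum_{v\in T}\ex_{f^*}(v)
=\sum_{v\in T}\ex_f(v)+\sum_{u\notin T,\,v\in T}(f^*-f)(u,v)
\le\ex_f(t)+\sum_{v\ne t}\res(v)\le\ex_f(t)+F .
\]

Decompose $f^*-f$ into cycles and simple paths that use only arcs on which it is positive, where each path goes from a vertex with $\ex_{f^*}<\ex_f$ to one with $\ex_{f^*}>\ex_f$. Since $\ex_f(t)\le\nu$, no path starts at $t$, and the paths ending at $t$ have total value $\nu-\ex_f(t)\le F$. Let $f'$ be $f$ plus these paths. Then $f'-f\le\min\{r,F\}$ and $\ex_{f'}(t)=\nu$. Every $v\notin\{s,t\}$ has $\ex_{f'}(v)\ge\min\{\ex_f(v),\ex_{f^*}(v)\}\ge0$. So $f'$ is a witness.
\end{proof}

\paragraph{Revealing.}
Let $\mu$ be the largest width of a hidden edge. The operation \textsc{Reveal} forms a new class with unit $\mu$ from all hidden edges of width greater than $\mu/2$. For each such edge it sets both records to the true labels. If the endpoints $v,u$ have $y(v)>y(u)$, it also pushes $r(v,u)$ along $(v,u)$.

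\begin{lemma}\label{lem:reveal}
\textsc{Reveal} preserves validity and witnesses.
\end{lemma}

\begin{proof}
(V1) is clear. Every new edge that is open at $v$ has record at least $y(v)$, which gives (V2). The flow pushed out of a vertex is at most the decrease in its reserve, so no surplus decreases. Nothing is pushed out of a vertex of label $0$. This gives (V3). Witnesses are preserved because $f$ and $r$ change only by pushes.
\end{proof}

\paragraph{Merging.}
Assume $F>0$. A class $K$ is \emph{old} if $\mu_K\ge\Lambda F$, and its \emph{rank} is $\lfloor\log|K|\rfloor$. The operation \textsc{Merge} takes two old classes $K_1,K_2$ of equal rank. First, all their current arcs stop being current. Then, for $i=1,2$, it replaces the residual capacity $r$ of each arc of each edge in $K_i$ by
\[
r'=\min\Bigl\{r,\ \bigl(\lfloor\Lambda r/\mu_{K_i}\rfloor+1\bigr)F\Bigr\}.
\]
Finally it replaces the two classes by the class $K_1\cup K_2$ with unit $\Lambda F$. Records are kept. Since $\Lambda F\le\mu_{K_i}$, we have
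\begin{equation}\label{eq:truncate}
\min\{r,F\}\le r'\le r
\qquad\text{and}\qquad
\frac{r}{\mu_{K_i}}\le\frac{r'}{\Lambda F}\le\frac{r}{\mu_{K_i}}+\frac1\Lambda .
\end{equation}
The new class has a larger rank, so each edge takes part in at most $\log m$ merges.

\begin{lemma}\label{lem:merge}
If the state is valid, no vertex is active, and a witness exists, then the same is true after \textsc{Merge}.
\end{lemma}

\begin{proof}
Surpluses and labels do not change, so (V3) holds and no vertex becomes active. By the first part of \eqref{eq:truncate}, the witness $f'$ of Lemma~\ref{lem:witness} remains a witness.

For (V1), consider the width of an edge divided by the unit of its class. This ratio lies in $(1/2,1]$ when the edge is revealed. By \eqref{eq:truncate}, a merge does not decrease it, and increases it by at most $2/\Lambda$. So it never exceeds $1+2(\log m)/\Lambda\le2$.

For (V2), cancelling current arcs lowers no ceiling, so consider the moment just after that. Fix $v$, and assume by symmetry that $\low(v,K_1)\le\low(v,K_2)$. We have $r'>0$ exactly when $r>0$, so $\low(v,K_1\cup K_2)=\low(v,K_1)$. The second part of \eqref{eq:truncate} gives $\inc(v,K_1\cup K_2,\theta)\ge\inc(v,K_1,\theta)$ for all $\theta$. Hence $\ceil(v,K_1\cup K_2)\ge\ceil(v,K_1)\ge y(v)-2$.
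\end{proof}

\section{The Maximum Flow Algorithm}

We now combine the procedures of Sections~\ref{sec:lazy} and~\ref{sec:classes} and prove Theorem~\ref{thm:main}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Maximum $(s,t)$-flow}
Set $f=0$, $r=c$, $y(s)=H$, and $y(v)=0$ for $v\ne s$. Hide all edges and sort them by width.\;
\While{\textup{some edge is hidden}}{
\lWhile{\textup{two old classes have equal rank}}{\textsc{Merge} them.}
\textsc{Reveal}.\;
\textsc{Discharge}.\;
}
Convert the preflow $f$ into a flow and return it.\;
\end{algorithm}

\paragraph{Correctness.}
Initially the state is valid, no vertex is active, and a witness exists. By Lemmas~\ref{lem:merge}, \ref{lem:reveal} and~\ref{lem:lazy}, the same holds after every iteration of the outer loop. At the end $F=0$, so Lemma~\ref{lem:witness} gives $\ex_f(t)=\nu$. Since $f$ is a preflow for the original capacities, the returned flow is maximum.

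\paragraph{Running Time.}
We bound the parameters $L$ and $M$ of Lemma~\ref{lem:lazy}. After the merging loop the old classes have distinct ranks, so there are at most $\log m+1$ of them. As $F$ only decreases, a class produced by a merge is old for as long as it exists. So every class that is not old was produced by \textsc{Reveal}. Let $\mu$ be the unit of the most recently revealed class. All hidden edges have width at most $\mu/2$, so $F\le m\mu$. The units of the classes that are not old therefore lie in $[\mu,\Lambda m\mu)$, and any two of them differ by a factor of at least $2$. Counting also the class revealed next, we get $L=O(\log n)$.

Each edge belongs to at most $\log m+1$ classes over time, so $M=O(m\log n)$. By Lemma~\ref{lem:lazy}, the calls to \textsc{Discharge} take $O(n^2\log^5n)$ time in total.

In a merge, the integer $\lfloor\Lambda r/\mu_{K_i}\rfloor\le2\Lambda$ is found by binary search, with $O(\log n)$ additions and comparisons. Thus revealing and merging take $O(M\log n)$ time. Sorting, examining the $O(\log n)$ classes in each of the at most $m$ iterations, and the final conversion take $O(m\log n)$ time.

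\paragraph{Size of the Numbers.}
The algorithm never divides: ceilings are computed and compared after multiplication by $\mu_K$. Every real that it computes is an integer combination of the capacities, of absolute value at most $n^{O(1)}$ times the largest capacity. For integer capacities all numbers are therefore integers of $O(\log(nU))$ bits. For rational capacities they have bit length polynomial in the input size. This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{BBLST25}

\bibitem[BBLST25]{BBLST25}
A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak, and T.-W. Tu.
Combinatorial maximum flow via weighted push-relabel on shortcut graphs. arXiv preprint, October 2025.

\bibitem[BBST24]{BBST24}
A.~Bernstein, J.~Blikstad, T.~Saranurak, and T.-W. Tu.
Maximum flow by augmenting paths in $n^{2+o(1)}$ time. In \emph{FOCS}, 2024.

\bibitem[BFGT16]{BFGT16}
M.~A. Bender, J.~T. Fineman, S.~Gilbert, and R.~E. Tarjan.
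A new approach to incremental cycle detection and related problems. \emph{ACM Trans. Algorithms}, 12(2), 2016.

\bibitem[BS80]{BS80}
J.~L. Bentley and J.~B. Saxe.
Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1(4), 1980.

\bibitem[CHM96]{CHM96}
J.~Cheriyan, T.~Hagerup, and K.~Mehlhorn.
An $o(n^3)$-time maximum-flow algorithm. \emph{SIAM J. Comput.}, 25(6), 1996.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

\bibitem[Din70]{Din70}
E.~A. Dinic.
Algorithm for solution of a problem of maximum flow in networks with power estimation. \emph{Soviet Math. Doklady}, 11, 1970.

\bibitem[DOSV25]{DOSV25}
D.~Dadush, J.~B. Orlin, A.~Sidford, and L.~A. V\'egh.
From incremental transitive cover to strongly polynomial maximum flow. arXiv preprint, 2025.

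\bibitem[EK72]{EK72}
J.~Edmonds and R.~M. Karp.
Theoretical improvements in algorithmic efficiency for network flow problems. \emph{J. ACM}, 19(2), 1972.

\bibitem[GR98]{GR98}
A.~V. Goldberg and S.~Rao.
Beyond the flow decomposition barrier. \emph{J. ACM}, 45(5), 1998.

\bibitem[GT88]{GT88}
A.~V. Goldberg and R.~E. Tarjan.
A new approach to the maximum-flow problem. \emph{J. ACM}, 35(4), 1988.

\bibitem[HJS26]{HJS26}
B.~Haeupler, Y.~Jiang, and T.~Saranurak.
Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556, 2026.

\bibitem[Kar74]{Kar74}
A.~V. Karzanov.
Determining the maximal flow in a network by the method of preflows. \emph{Soviet Math. Doklady}, 15, 1974.

\bibitem[KRT94]{KRT94}
V.~King, S.~Rao, and R.~E. Tarjan.
A faster deterministic maximum flow algorithm. \emph{J. Algorithms}, 17(3), 1994.

\bibitem[Li26]{Li26}
J.~Li.
Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633, 2026.

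\bibitem[LW26]{LW26}
J.~Li and A.~Wice.
Maximum flow without the outer IPM. arXiv:2608.17384, 2026.

\bibitem[Orl13]{Orl13}
J.~B. Orlin.
Max flows in $O(nm)$ time, or better. In \emph{STOC}, 2013.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\bibitem[vdB+21]{vdB21}
J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang.
Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. In \emph{STOC}, 2021.

\bibitem[Wic26]{Wic26}
A.~Wice.
Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496, 2026.

\end{thebibliography}
\end{document}
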